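\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\newtheorem{introthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\EE}{\mathbb E}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Inverse scattering with rough electromagnetic media]{Local Near-Field Data Determine Electromagnetic Media with Square-Integrable Gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
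We study the inverse problem for the time-harmonic Maxwell equations in an isotropic body whose permittivity, conductivity and permeability are bounded and have one derivative in $L^2$. At any single frequency, these parameters are determined by the Cauchy data on the boundary. They are also determined by the near field of dipoles, with sources and receivers confined to two small patches of a surrounding sphere. Uniqueness was previously known for Lipschitz parameters; here neither continuity nor smallness is assumed. The Runge approximation by point sources of Cañizares reduces the second result to the first, which we prove with the averaged trace norm method of Chen, Jiang, Liu and Tao. To these we add a div--curl estimate on a subspace of small codimension, and a choice of polarizations that makes unique continuation inside the body unnecessary.
\end{abstract}

\maketitle

\section{Introduction}

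Let $\Omega\subset\R^3$ be a bounded Lipschitz domain and let $k>0$ be a fixed frequency. The media in this paper are pairs of complex functions with
\begin{equation}\label{class}
\gamma,\mu\in H^1(\Omega)\cap L^\infty(\Omega),\qquad \Re\gamma,\ \Re\mu\ge c>0 .
\end{equation}
Here $\mu$ is the permeability, $\Re\gamma$ the permittivity and $k\Im\gamma$ the conductivity. Such functions can be discontinuous on a dense set, as one sees by adding translates of $x_1/|x|$. The fields solve
\begin{equation}\label{M}\tag{M}
\curl E=ik\mu H,\qquad \curl H=-ik\gamma E .
\end{equation}

For the scattering problem we set $\gamma=\mu=1$ outside $\Omega$, allowing a jump across $\partial\Omega$, and we assume that
\begin{equation}\label{passive}
\Im\gamma,\ \Im\mu\ge0,\qquad \R^3\setminus\overline\Omega\ \text{ is connected}.
\end{equation}
Write $F=(E,iH)$ and $\mathsf c=\operatorname{diag}(\gamma-1,\mu-1)$, and let $S$ exchange the two entries of a pair. Then \eqref{M} reads $(\curl-kS)F=kS\mathsf cF$. The radiating field generated by a source $J$ is
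\[
\G J=(k^2+\nabla\dv+kS\curl)(\Phi*J),\qquad \Phi(x)=\frac{e^{ik|x|}}{4\pi|x|}.
\]
It satisfies $(\curl-kS)\G J=kSJ$. An electric dipole at $y\notin\overline\Omega$ with moment $d\in\R^3$ emits the wave $F^{in}_{y,d}=\G\big((d,0)\delta_y\big)$, and the direct problem is
\begin{equation}\label{S}\tag{S}
F=F^{in}_{y,d}+F^{sc},\qquad F^{sc}=\G(\mathsf cF).
\end{equation}
Section \ref{sec:direct} solves it by a standard Fredholm argument.

\begin{introthm}\label{thm1}
Assume \eqref{class} and \eqref{passive}. Then \eqref{S} has a solution $F\in L^2(\Omega)^6$, and all solutions give the same scattered field $F^{sc}$ outside $\overline\Omega$.
\end{introthm}

We denote the electric part of this field by $E^{sc}(x;y,d)$. Our main results are the next two theorems.

\begin{introthm}\label{thm2}
Let $(\gamma_1,\mu_1)$ and $(\gamma_2,\mu_2)$ satisfy \eqref{class} and \eqref{passive}. Let $\Sigma_1,\Sigma_2$ be non-empty open subsets of a sphere enclosing $\overline\Omega$. Suppose that
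\[
d'\cdot E_1^{sc}(x;y,d)=d'\cdot E_2^{sc}(x;y,d)
\]
for all $y\in\Sigma_1$, $x\in\Sigma_2$ and all vectors $d$, $d'$ tangent to the sphere at $y$, $x$ respectively. Then $\gamma_1=\gamma_2$ and $\mu_1=\mu_2$.
\end{introthm}

The two patches may be disjoint, and no frequency is excluded. We deduce Theorem \ref{thm2} from the corresponding statement for boundary measurements. Let $C_{\gamma,\mu}$ be the set of traces $(\nu\times E,\nu\times H)$ on $\partial\Omega$ of the solutions $E,H\in H(\curl,\Omega)$ of \eqref{M}.

\begin{introthm}\label{thm3}
Let $(\gamma_1,\mu_1)$ and $(\gamma_2,\mu_2)$ satisfy \eqref{class}. If $C_{\gamma_1,\mu_1}=C_{\gamma_2,\mu_2}$, then $\gamma_1=\gamma_2$ and $\mu_1=\mu_2$.
\end{introthm}

This boundary problem was posed by Somersalo, Isaacson and Cheney \cite{SIC}. For smooth parameters it was solved by Ola, Päivärinta and Somersalo \cite{OPS}, after work of Sun and Uhlmann \cite{SuU} and, on scattering, of Colton and Päivärinta \cite{CP}. Ola and Somersalo \cite{OS} then reduced it to a matrix Schrödinger equation. Caro and Zhou \cite{CZ} proved uniqueness for $C^1$ parameters, and Pichler \cite{Pi} for Lipschitz ones. As far as we know, the problem has remained open in $W^{1,p}$ for every finite $p$. Theorem \ref{thm3} settles it for all $p\ge2$, which includes the scale-invariant exponent $p=3$.

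The scalar conductivity equation is better understood. The $C^1$ and Lipschitz cases are due to Haberman and Tataru \cite{HT} and to Caro and Rogers \cite{CR}. Haberman \cite{H1} reached $W^{1,n}$ in dimensions $n=3,4$. Recently Chen, Jiang, Liu and Tao treated $W^{1,n}$ in the remaining dimensions \cite{C1}, and then $H^1\cap L^\infty$ and some fractional classes \cite{C2}. The last paper is the closest to ours.

Our reduction of Theorem \ref{thm2} to Theorem \ref{thm3} follows Cañizares \cite{Ca}, who approximated solutions of a rough Schrödinger equation in $L^2$ by waves emitted from a small patch. He obtained an orthogonality relation for all solutions, and tested it on complex geometrical optics (CGO) solutions. In Section \ref{sec:runge} we prove such an approximation for dipoles. Since $L^2$ is the energy space of \eqref{M}, it needs no upgrade by interior regularity. We then state the orthogonality relation for the augmented first-order system of \cite{OS}, written with quaternions as in Kravchenko \cite{Kr}. As in \cite{CZ}, it pairs a Maxwell field with an arbitrary solution of the transposed system. The boundary values of the parameters, which are needed at this step, are recovered in Appendix \ref{app}.

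The CGO solutions, which go back to Sylvester and Uhlmann \cite{SU}, are constructed in Section \ref{sec:cgo}. We use Hähner's periodic setting \cite{Ha} and the weighted norms and averaging of \cite{HT,H1}. From \cite{C1,C2} we take the following idea. One superposes exponentials $e^{\zeta\cdot x}$ with a common real part of size $\tau$, discards $o(\tau)$ directions in the space of superpositions, and measures the error in trace norm.

Three further difficulties are specific to Maxwell's equations. First, the domain of the first-order system depends on the medium, and at high frequencies the system is not a small perturbation of the free one. We control those frequencies with a div--curl estimate, Lemma \ref{high}. Second, the auxiliary scalar components must vanish, although their equation may have non-zero solutions. We show that this costs only $o(\tau)$ more directions. Third, the proofs in \cite{CZ,Pi} end with unique continuation for a semilinear elliptic system. Here its first-order coefficients would lie only in $L^2$, a class in which unique continuation fails in general \cite{KT}. Instead we pair a wave of electric type with one of magnetic type. This isolates an off-diagonal entry of the potential of \cite{OS}, which gives the product $\gamma\mu$ directly. An energy identity then separates the two factors.

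\begin{remark}
The class \eqref{class} does not allow jumps across surfaces inside $\Omega$, and we do not know whether the exponent $2$ is optimal. For the conductivity equation, non-uniqueness among bounded measurable coefficients has been announced in \cite{OA}; see also \cite{C2}.
\end{remark}

The dot product and the pairing $\langle f,g\rangle=\int f\cdot g$ are bilinear. We write $\widehat f(\eta)=\int e^{-i\eta\cdot x}f\,dx$, $\langle\eta\rangle=1+|\eta|$ and $B_r=\{|x|<r\}$.

\section{Direct scattering}\label{sec:direct}

In this section we assume \eqref{class} and \eqref{passive}. Note that $\G$ is symmetric for $\langle\cdot,\cdot\rangle$. We use Rellich's lemma in the following form \cite[Chapter 6]{CK}: a radiating solution of the free Maxwell equations whose flux $\Re\int\nu\cdot(E\times\overline H)$ through a sphere is non-positive vanishes outside that sphere.

\begin{lemma}\label{rellich}
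Let $J\in L^2(\Omega)^6$ and $(E,iH)=\G J$, and fix a sphere enclosing $\overline\Omega$. Suppose that the flux through it is non-positive, or that $\nu\times E$ vanishes on a non-empty open subset of it. Then $\G J=0$ outside $\overline\Omega$, and $\G J|_\Omega\in H_0(\curl,\Omega)^2$.
\end{lemma}

\begin{proof}
The field $\G J$ is analytic outside $\overline\Omega$. In the second case $\nu\times E$ therefore vanishes on the whole sphere, and the flux is zero. In both cases $\G J$ vanishes outside the sphere, hence on the connected set $\R^3\setminus\overline\Omega$. Finally, $\G J$ and $\curl\G J=kS(\G J+J)$ are locally square integrable in $\R^3$, so the tangential traces on $\partial\Omega$ vanish.
\end{proof}

\begin{prop}\label{fred}
The operator $I-\G\mathsf c$ is Fredholm on $L^2(\Omega)^6$. If $F$ is in its kernel, then $\G(\mathsf cF)=0$ outside $\overline\Omega$.
\end{prop}

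\begin{proof}
Let $\G_0$ be the operator $\G$ with $k=0$. Thus $\G_0J=-\nabla u$, where $u\in\dot H^1(\R^3)^2$ and $\Delta u=\dv J$. The kernel of $\G-\G_0$ is $O(|x-y|^{-2})$, so this difference is compact on $L^2(\Omega)^6$. The equation $F-\G_0\mathsf cF=f$ is equivalent to
\[
F=f-\nabla u\ \text{ in }\Omega,\qquad \dv\big((1+\mathsf c)\nabla u\big)=\dv(\mathsf cf)\ \text{ in }\R^3,
\]
which is uniquely solvable by the Lax--Milgram theorem. This proves the first claim.

If $F$ is in the kernel, then $\G(\mathsf cF)$ is a radiating solution of \eqref{M} in $\R^3$. Its flux through a large sphere is $-k\int(\Im\gamma\,|E|^2+\Im\mu\,|H|^2)\le0$, and Lemma \ref{rellich} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Uniqueness outside $\overline\Omega$ follows from Proposition \ref{fred}. For existence, let $J$ annihilate the closed range of $I-\G\mathsf c$, so that $J=\mathsf c\,\G J$. Then $\G J|_\Omega$ is in the kernel of $I-\G\mathsf c$, and hence $\G J=0$ outside $\overline\Omega$. It follows that $\langle F^{in}_{y,d},J\rangle=(d,0)\cdot\G J(y)=0$.
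\end{proof}

\section{Runge approximation and orthogonality relation}\label{sec:runge}

We first reduce Theorem \ref{thm2} to Theorem \ref{thm3}. Then we turn the equality of the Cauchy data into an orthogonality relation, Proposition \ref{ortho}.

\subsection{Runge approximation}
Let $\mathcal F$ be the space of $F\in L^2(\Omega)^6$ with $\curl F=kSF$ in $\Omega$. In this subsection the hypotheses are those of Theorem \ref{thm2}.

\begin{prop}[Runge approximation]\label{runge}
The waves $F^{in}_{y,d}$, with $y\in\Sigma_1$ and $d$ tangent at $y$, span a dense subspace of $\mathcal F$ in the norm of $L^2(\Omega)$.
\end{prop}

\begin{proof}
Let $J\in L^2(\Omega)^6$ annihilate these waves. By the symmetry of $\G$, the electric part of $\G J$ has no tangential component on $\Sigma_1$. Lemma \ref{rellich} gives $\G J\in H_0(\curl,\Omega)^2$. For every $F\in\mathcal F$ we may therefore integrate by parts:
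\[
k\langle J,F\rangle=\langle(\curl-kS)\G J,SF\rangle=\langle\G J,S(\curl-kS)F\rangle=0.\qedhere
\]
\end{proof}

\begin{cor}\label{cauchy}
The hypotheses of Theorem \ref{thm2} imply $C_{\gamma_1,\mu_1}=C_{\gamma_2,\mu_2}$.
\end{cor}

\begin{proof}
Let $F_1$ be a solution in $\Omega$ for the first medium. Then $F^{in}=(I-\G\mathsf c_1)F_1$ lies in $\mathcal F$, so it is a limit of combinations $F^{in}_n$ of dipole waves from $\Sigma_1$. Each operator $I-\G\mathsf c_j$ has a bounded right inverse on its closed range. Applying it to $F_n^{in}$, we get total waves $F_{j,n}$ that converge to solutions of $(I-\G\mathsf c_j)F_j'=F^{in}$.

By the hypothesis on $\Sigma_2$ and Lemma \ref{rellich}, $\G(\mathsf c_1F_{1,n}-\mathsf c_2F_{2,n})$ vanishes outside $\overline\Omega$. So does its limit $\G(\mathsf c_1F'_1-\mathsf c_2F'_2)$, and by Proposition \ref{fred} we may replace $F_1'$ with $F_1$. Hence
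\[
F_1-F_2'=\G(\mathsf c_1F_1-\mathsf c_2F_2')\in H_0(\curl,\Omega)^2 .
\]
Thus $F_2'$ is a solution for the second medium with the Cauchy data of $F_1$. The other inclusion is symmetric.
\end{proof}

\subsection{The first-order system}
From now on the two media are as in Theorem \ref{thm3}. After a dilation, $\overline\Omega\subset B_1$. Set
\[
a_j=\tfrac12\log\gamma_j,\qquad b_j=\tfrac12\log\mu_j,\qquad \kappa_j=ke^{a_j+b_j}.
\]
The functions $a_j,b_j$ are in $H^1(\Omega)$. They take values in a closed rectangle that contains $0$ and lies in the strip $|\Im z|<\pi/4$. Extend $a_1,b_1$ to $H^1$ functions compactly supported in $B_1$, truncating the real and imaginary parts so as to stay in the rectangle. Put $a_2=a_1$ and $b_2=b_1$ outside $\Omega$. By Proposition \ref{boundary} the traces match, so $a_2,b_2\in H^1(\R^3)$. We work with these extensions for the rest of the proof, and omit $j$ when possible.

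Let $\HH=\mathbb C\oplus\mathbb C^3$ be the complex quaternions, written $f=f_0+\vec f$, with the product $uv=-u\cdot v+u\times v$ for vectors $u,v$. Left and right multiplication by a vector $v$ are denoted by $L_v$ and $R_v$. These matrices are antisymmetric, and $L_uR_v=R_vL_u$. The operator
\[
Df=\sum_lL_{e_l}\partial_lf=-\dv\vec f+\nabla f_0+\curl\vec f
\]
is formally symmetric, and $D^2=-\Delta$. We let $D$ and $L_v$ act entrywise on $\HH^2$. Define
\begin{equation}\label{Da}
D_af=-e^{-a}\dv(e^a\vec f\,)+e^{-a}\nabla(e^af_0)+e^a\curl(e^{-a}\vec f\,).
\end{equation}
By definition, its \emph{domain} consists of the $f\in L^2_{loc}$ for which each of the three derivatives in \eqref{Da} is in $L^2_{loc}$. The domain contains the smooth functions, because $\nabla a\in L^2$. On it we have $D_af=Df+R_{\nabla a}f$ as distributions, since the three derivatives can be tested against $H^1$ functions. Integrating each term by parts gives
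\begin{equation}\label{green}
\langle D_af,g\rangle=\langle f,D_{-a}g\rangle
\end{equation}
for $f,g$ in the respective domains, when one of them has compact support.

Consider the matrix
\[
M=\begin{pmatrix}R_{\nabla a}&-\kappa\\-\kappa&R_{\nabla b}\end{pmatrix}.
\]
We give $D+M$ the domain of $D_a\oplus D_b$. The matrices $-M$ and $\pm M^t$ have the same form, with some of the signs of $a,b,\kappa$ changed, and we assign their domains by the same rule. Solutions are always required to lie in the domain. By \eqref{Da}, the map $(E,H)\mapsto X=(e^aE,ie^bH)$ identifies the solutions of \eqref{M} with the solutions of $(D+M)X=0$ whose two scalar parts vanish. We call these \emph{Maxwell solutions}.

\begin{lemma}\label{scalar}
Let $M=M_j$ and let $(D+M)X=0$ in an open set, where $X=(f,g)$. Put $\Psi=(f_0,g_0)$ and $\Xi=(D+M)\Psi$. Then $\Xi$ is in the domain of $D-M$, and $(D-M)\Xi=0$.
\end{lemma}

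\begin{proof}
The equations are $D_af=\kappa g$ and $D_bg=\kappa f$. Multiply the vector part of the first by $e^{-a}$, take the divergence, and use the scalar part of the second. This gives
\begin{equation}\label{sceq}
\dv\big(e^{-2a}\nabla(e^af_0)\big)=k\dv(e^b\vec g\,)=-e^{-a}\kappa^2f_0 .
\end{equation}
The entries of $\Xi$ are $\Xi_1=-\kappa g_0+e^{-a}\nabla(e^af_0)$ and $\Xi_2=-\kappa f_0+e^{-b}\nabla(e^bg_0)$. Since $e^{-a}\kappa g_0=ke^bg_0\in H^1_{loc}$, equation \eqref{sceq} shows that $\Xi_1$ is in the domain of $D_{-a}$, and that
\[
D_{-a}\Xi_1=\kappa^2f_0-ke^a\nabla(e^bg_0)=-\kappa\Xi_2 .
\]
The second entry is treated in the same way.
\end{proof}

Let $M$ be any of the matrices $\pm M_j,\pm M_j^t$. Let $M_0=\pm kS$ be its constant value outside $B_1$, and put $V=M-M_0\in L^2$. Since $V$ commutes with every $L_v$, the operator
\begin{equation}\label{P}
P=V(D-M_0)-(D+M_0)V=-\sum_lL_{e_l}(\partial_lV)-VM_0-M_0V
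\end{equation}
acts on smooth functions as multiplication by a matrix of distributions, and $|\widehat P(\eta)|\lesssim\langle\eta\rangle|\widehat V(\eta)|$. Set
\[
Q[M]=P-V^2=k^2-M^2-\sum_lL_{e_l}(\partial_lM),
\]
so that formally $(D+M)(D-M)=-\Delta-k^2+Q[M]$.

We need only one column of $Q[M_j]$. We have $M_j(1,0)=(\nabla a_j,-\kappa_j)$ and $M_j^2(1,0)=(\kappa_j^2-\nabla a_j\cdot\nabla a_j,-\nabla\kappa_j)$. Therefore
\begin{equation}\label{column}
Q[M_j](1,0)=(q_j,2\nabla\kappa_j),\qquad q_j=\Delta a_j+\nabla a_j\cdot\nabla a_j+k^2-\kappa_j^2 .
\end{equation}

\subsection{The orthogonality relation}
Fix $\chi\in C_c^\infty(B_2)$ equal to one near $\overline{B_1}$, and define the antisymmetric form $W(X,Y)=\langle L_{\nabla\chi}X,Y\rangle$.

\begin{prop}\label{ortho}
Let $X$ be a Maxwell solution for the first medium in $B_2$, and let $(D+M_2^t)Y=0$ in $B_2$. Then $W(X,Y)=0$.
\end{prop}

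\begin{proof}
Inside $\Omega$, replace the fields of $X$ by fields for the second medium with the same tangential traces. The result is a Maxwell solution $\widetilde X$ for the second medium in $B_2$, equal to $X$ outside $\Omega$. By \eqref{green},
\[
W(X,Y)=\langle(D+M_2)(\chi\widetilde X),Y\rangle=\langle\chi\widetilde X,(D+M_2^t)Y\rangle=0.\qedhere
\]
\end{proof}

\section{CGO solutions and proof of Theorems \ref{thm2} and \ref{thm3}}\label{sec:cgo}

\subsection{A priori estimates}
Let $M$ be any of $\pm M_j,\pm M_j^t$. For $T\in SO(3)$ and large $\tau$, put
\[
\theta=Te_1,\quad \rho=(\tau^2+k^2)^{1/2},\quad \mathcal C=T(-\pi,\pi)^3\supset\overline{B_2},\quad \Gamma=T\big((\mathbb Z+\tfrac12)\times\mathbb Z^2\big).
\]
Let $\mathcal H=L^2(\mathcal C,e^{-2\tau\theta\cdot x}dx;\HH^2)$, with norm $\|\cdot\|$. We expand its elements in the orthogonal basis $e^{(\tau\theta+i\xi)\cdot x}$, $\xi\in\Gamma$. Functions on $\mathcal C$, and distributions compactly supported in it, are extended to $\R^3$ with the quasi-periodicity of this basis. The coefficients $a,b,\kappa$ are extended periodically. Let $\mathcal D_M$ be the set of elements of $\mathcal H$ whose extension lies in the domain of $D+M$.

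In this basis $-\Delta-k^2$ is the multiplier
\[
p(\xi)=|\xi|^2-\rho^2-2i\tau\theta\cdot\xi .
\]
Put $w=\tau+|p|$. On $\Gamma$ we have $|\theta\cdot\xi|\ge1/2$, and so $w\le2|p|$. Let $\Lambda$ be the multiplier $w^{1/2}$, and let $\Pi$ be the projection onto $|\xi|\le N_0\tau$, where $N_0\ge3$ will be fixed in Lemma \ref{high}. The projection has finite rank and acts on distributions. We have
\begin{equation}\label{trivial}
\|\Lambda\Pi\|+\|(D\pm M_0)\Pi\|\lesssim\tau,\qquad\|\Lambda^{-1}\|\le\tau^{-1/2}.
\end{equation}

Constants do not depend on $\tau$, on $T$, or on the parameter $\delta$ below, unless this is indicated. A statement holds \emph{under $o(\tau)$ conditions} if it holds on the common kernel of at most $n(\tau)$ continuous linear functionals, where $n(\tau)=o(\tau)$ is independent of $T$. A family of operators $A$ is \emph{negligible} if, for every $\delta>0$, the inequality $\|Af\|\le\delta\|f\|$ holds under $o(\tau)$ conditions. At most $\delta^{-2}\|A\|_{\HS}^2$ singular values of $A$ exceed $\delta$, so $\|A\|_{\HS}^2=o(\tau)$ is sufficient.

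If $u\in L^2$ is supported in $B_1$, then $u=\chi u$, and the Cauchy--Schwarz inequality gives $|\widehat u|^2\lesssim|\widehat u|^2*\langle\cdot\rangle^{-4}$. We can therefore fix an even, bounded, integrable function $m$ such that, for all our choices of $M$,
\begin{equation}\label{m}
|\widehat V|^2+|\widehat{\nabla e^{\pm a}}|^2+|\widehat{\nabla e^{\pm b}}|^2\le m,\qquad m(\eta')\lesssim m(\eta)\ \text{ if }|\eta-\eta'|\le1 .
\end{equation}
The weight $w$ has the second property as well, on $|\xi|\le N_0\tau+1$. Thus lattice sums involving $m$ and $w$ are bounded by the corresponding integrals, uniformly in $T$.

We start with the operator $D_a$ on the unweighted space, which is spanned by $e^{i\xi\cdot x}$, $\xi\in\Gamma$.

\begin{lemma}\label{hodge}
On the unweighted space, $D_a$ is a bijection from its domain onto $L^2$, with compact inverse. Moreover,
\begin{equation}\label{three}
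\|\nabla(e^af_0)\|+\|\dv(e^a\vec f\,)\|+\|\curl(e^{-a}\vec f\,)\|\lesssim\|D_af\| .
\end{equation}
The same holds for $-a$ and $\pm b$.
\end{lemma}

\begin{proof}
With $u=e^af_0$ and $F=e^{-a}\vec f$, the equation $D_af=g$ reads
\[
e^{-2a}\nabla u+\curl F=e^{-a}\vec g,\qquad-\dv(e^{2a}F)=e^ag_0 .
\]
Recall that $|\xi|\ge1/2$ on $\Gamma$ and that $\Re e^{\pm2a}\gtrsim1$. By the Lax--Milgram theorem there is exactly one $u\in H^1$ for which $e^{-a}\vec g-e^{-2a}\nabla u$ is divergence free. This field is the curl of exactly one divergence-free $F^\perp\in H^1$. Then $F=F^\perp+\nabla v$, and the second equation determines $v\in H^1$, again by Lax--Milgram. This proves bijectivity and \eqref{three}.

The maps $g\mapsto u\in L^2$, $g\mapsto F^\perp\in L^2$ and $g\mapsto e^ag_0\in H^{-1}$ are compact, and $\nabla v\in L^2$ depends boundedly on the last two. Hence the inverse is compact.
\end{proof}

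\begin{lemma}[High frequencies]\label{high}
If $N_0$ is large enough, then for large $\tau$ the inequality
\[
\tau\|f\|\le\|(D+M)f\|
\]
holds for $f\in\mathcal D_M$ with $\Pi f=0$, under $o(\tau)$ conditions.
\end{lemma}

\begin{proof}
We first work on the unweighted space, with $f$ in the domain of $D_a$ and $\Pi f=0$. Let $\lambda=N_0\tau/2$ and let $\Pi'$ be the projection onto $|\xi|\le\lambda$. By \eqref{m},
\[
\|\Pi'e^{\pm a}(1-\Pi)\|_{\HS}^2\lesssim\lambda^3\sum_{\eta\in T\mathbb Z^3,\ |\eta|>\lambda}\frac{m(\eta)}{|\eta|^2}\lesssim\lambda\int_{|\eta|>\lambda-1}m=o(\tau).
\]
Given $\delta>0$, we may thus assume that $\|\Pi'(e^{\pm a}f)\|\le\delta\|f\|$. By \eqref{three},
\[
\|f_0\|\lesssim\|e^af_0\|\lesssim\delta\|f\|+\lambda^{-1}\|D_af\| .
\]
For the vector part put $F=e^a\vec f$ and $G=e^{-a}\vec f$. Then $\Re(F\cdot\overline G)=\cos(2\Im a)|\vec f\,|^2\gtrsim|\vec f\,|^2$. The Fourier coefficients satisfy
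\[
|\xi|\,|F_\xi\cdot\overline{G_\xi}|\le|\xi\cdot F_\xi||G_\xi|+|F_\xi||\xi\times G_\xi| .
\]
Use this for $|\xi|>\lambda$, and the assumption on $\Pi'$ for $|\xi|\le\lambda$. Parseval's identity and \eqref{three} give
\[
\|\vec f\,\|^2\lesssim\delta^2\|f\|^2+\lambda^{-1}\|D_af\|\|f\| .
\]
For a fixed small $\delta$ we conclude that $N_0\tau\|f\|\le C_0\|D_af\|$, with $C_0$ independent of $N_0$. The same holds for $b$.

After conjugation by $e^{\tau\theta\cdot x}$, the operator $D+M$ becomes $(D_a\oplus D_b)+\tau L_\theta-\kappa S$. The last two terms together have norm at most $2\tau$ for large $\tau$. It is therefore enough to take $N_0\ge3C_0$.
\end{proof}

Fix such an $N_0$, and define
\[
\varepsilon(\tau)=\tau^{-1}\int_{|\eta|\le3N_0\tau}\langle\eta\rangle m(\eta)\,d\eta .
\]
Since $\sum_{l\ge1}\varepsilon(2^l)\lesssim\int m<\infty$, there is a sequence $\tau\to\infty$ along which $\varepsilon(\tau)\log\tau\to0$. From now on $\tau$ is a large element of this sequence. This way of gaining a logarithm was used by Haberman \cite{H2}.

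\begin{lemma}[Low frequencies]\label{low}
The operators $V\Pi\Lambda^{-1}$, $\Lambda^{-1}\Pi V$ and $\Lambda^{-1}\Pi P\Pi\Lambda^{-1}$ are negligible on $\mathcal H$.
\end{lemma}

\begin{proof}
With $s=\theta\cdot\xi$ and $r=|\xi|$ we have $w\gtrsim\tau(1+|s|+|r-\rho|)$. After integration in the angle about $\theta$, Lebesgue measure is $2\pi r\,dr\,ds$. Summing over $\xi\in\Gamma$ with $|\xi|\le N_0\tau$, we obtain
\[
\sum w(\xi)^{-1}\lesssim\tau,\qquad\sum w(\xi)^{-2}\lesssim\tau^{-1}\log\tau .
\]
Write $V=V'+V''$, with $V'$ bounded and $\|V''\|_{L^2}$ as small as we please. In the first two operators, $V'$ contributes an operator of norm at most $\tau^{-1/2}\|V'\|_\infty$. The contribution of $V''$ has squared Hilbert--Schmidt norm $\lesssim\tau\|V''\|_{L^2}^2$. Hence both are negligible.

For the third operator, the Cauchy--Schwarz inequality in $\xi$, at fixed $\eta=\xi-\xi'$, gives
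\[
\sum_{|\xi|,|\xi'|\le N_0\tau}\frac{|\widehat P(\xi-\xi')|^2}{w(\xi)w(\xi')}\lesssim\frac{\log\tau}{\tau}\sum_{|\eta|\le2N_0\tau}\langle\eta\rangle^2m(\eta)\lesssim\tau\,\varepsilon(\tau)\log\tau=o(\tau).\qedhere
\]
\end{proof}

Let $Z^{in}$ be a smooth $\HH^2$-valued solution of $(\Delta+k^2)Z^{in}=0$ in $\R^3$. Put $X^{in}=(D-M_0)Z^{in}$, so that $(D+M_0)X^{in}=0$. We look for $Z^{sc}\in\mathcal D_{-M}$ and $X^{sc}\in\mathcal D_M$ with
\begin{equation}\label{system}
(D-M)Z^{sc}-X^{sc}=VZ^{in},\qquad(D+M)X^{sc}=-VX^{in}.
\end{equation}
In $\mathcal C$, the sums $Z=Z^{in}+Z^{sc}$ and $X=X^{in}+X^{sc}$ then satisfy $X=(D-M)Z$ and $(D+M)X=0$. We write $Z^\ell=\Pi Z^{sc}$ and $Z^h=(1-\Pi)Z^{sc}$, and likewise for $X^{sc}$. Finally, set
\begin{gather*}
U=X^h+(1-\Pi)VZ^{in}-\Pi VZ^{sc},\\
\mathcal E=\|\Lambda^{-1}\Pi PZ^{in}\|+\|(1-\Pi)VZ^{in}\|+\tau^{-1}\|(1-\Pi)VX^{in}\| .
\end{gather*}

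\begin{prop}\label{apriori}
For every small $\delta>0$ and for large $\tau$, the solutions $(Z^{in},Z^{sc},X^{sc})$ of \eqref{system} satisfy
\[
\|\Lambda Z^\ell\|+\tau\|Z^h\|+\|U\|+\tau^{-1/2}\|X^{sc}\|\lesssim\mathcal E+\delta\|VZ^{in}\|
\]
under $o(\tau)$ conditions.
\end{prop}

\begin{proof}
As distributions, $(D-M_0)Z^{sc}=X^{sc}+VZ$ and $(D+M_0)X^{sc}=-VX$. Applying $\Pi$ gives
\begin{equation}\label{loweq}
X^\ell=(D-M_0)Z^\ell-\Pi VZ,\qquad(D+M_0)X^\ell=-\Pi VX .
\end{equation}
In particular,
\begin{equation}\label{X}
X=(D-M_0)(Z^{in}+Z^\ell)-\Pi VZ+X^h .
\end{equation}
Apply $D+M_0$ to the first equation of \eqref{loweq}, and use \eqref{X} and \eqref{P}. Also subtract \eqref{loweq} from the original equations. We obtain
\begin{equation}\label{threeeq}
\begin{aligned}
(-\Delta-k^2)Z^\ell&=-\Pi P(Z^{in}+Z^\ell)+\Pi V(\Pi VZ-X^h)+(D+M_0)\Pi VZ^h,\\
(D+M)X^h&=-(1-\Pi)V(X^{in}+X^\ell)+\Pi VX^h,\\
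(D-M)Z^h&=X^h+(1-\Pi)V(Z^{in}+Z^\ell)-\Pi VZ^h .
\end{aligned}
\end{equation}
Note that $X^h\in\mathcal D_M$ and $Z^h\in\mathcal D_{-M}$, because $X^\ell$ and $Z^\ell$ are smooth. By Lemmas \ref{high} and \ref{low}, under $o(\tau)$ conditions we have
\begin{gather*}
\tau\|X^h\|\le\|(D+M)X^h\|,\qquad\tau\|Z^h\|\le\|(D-M)Z^h\|,\\
\|Vu\|+\|\Lambda^{-1}\Pi Pu\|\le\delta\|\Lambda u\|\quad\text{for }u=Z^\ell,\ X^\ell,\\
\|\Lambda^{-1}\Pi Vu\|\le\delta\|u\|\quad\text{for }u=Z^h,\ X^h,\ \Pi VZ .
\end{gather*}
Let $\N=\|\Lambda Z^\ell\|+\tau\|Z^h\|+\|X^h\|$ and $\N'=\N+\|VZ^{in}\|$. These inequalities, with \eqref{trivial} and \eqref{loweq}, give successively
\begin{gather*}
\|VZ^\ell\|+\|\Pi VZ^h\|\lesssim\delta\N,\qquad\|\Pi VZ\|\lesssim\N',\\
\|\Lambda X^\ell\|\lesssim\tau\N',\qquad\|VX^\ell\|+\|\Pi VX^h\|\lesssim\delta\tau\N' .
\end{gather*}
Since $w\le2|p|$ on $\Gamma$, the three equations \eqref{threeeq} now yield
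\begin{align*}
\|\Lambda Z^\ell\|&\lesssim\|\Lambda^{-1}\Pi PZ^{in}\|+\delta\N',\\
\|X^h\|&\lesssim\tau^{-1}\|(1-\Pi)VX^{in}\|+\delta\N',\\
\tau\|Z^h\|&\lesssim\|X^h\|+\|(1-\Pi)VZ^{in}\|+\delta\N .
\end{align*}
For small $\delta$ it follows that $\N\lesssim\mathcal E+\delta\|VZ^{in}\|$. Moreover $\|U\|\lesssim\N+\mathcal E$, and \eqref{loweq} gives $\|X^{sc}\|\lesssim\tau^{1/2}\N+\|VZ^{in}\|$. This proves the claim once $\tau\ge\delta^{-2}$.
\end{proof}

\begin{cor}\label{kernel}
The left-hand side of \eqref{system} defines a Fredholm operator $\mathcal D_{-M}\times\mathcal D_M\to\mathcal H^2$, for the graph norms. Its kernel and cokernel have dimension $o(\tau)$.
\end{cor}

\begin{proof}
After conjugation by $e^{\tau\theta\cdot x}$, it is a compact perturbation of an isomorphism, by Lemma \ref{hodge}. So it has index zero. Proposition \ref{apriori} with $Z^{in}=0$ shows that an element of the kernel which satisfies $o(\tau)$ conditions is zero.
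\end{proof}

\subsection{Existence of CGO solutions}
For $0\le t\le1$ put
\[
\omega_t=T(0,\cos t,\sin t),\qquad\zeta_t=\tau\theta+i\rho\omega_t ,
\]
so that $\zeta_t\cdot\zeta_t=-k^2$. We denote by $\EE$ the average over $T\in SO(3)$. The errors will be measured by the quantity $\sigma=\sigma(\tau,T)\ge0$ defined by
\[
\sigma^2=\int_{|\eta|>\tau}m(\eta)\,d\eta+\int_0^1\!\int_{|\eta|\le3N_0\tau}\frac{\langle\eta\rangle^2m(\eta)}{w(\rho\omega_t+\eta)}\,d\eta\,dt .
\]

\begin{lemma}\label{average}
We have $\EE\sigma^2\to0$ as $\tau\to\infty$. Let $u:[0,1]\to\HH^2$ be continuous with $|u|\lesssim1$, and put $u_g=\int_0^1g(t)e^{\zeta_t\cdot x}u(t)\,dt$. As maps from $L^2(0,1)$ to $\mathcal H$,
\begin{itemize}
\item[(a)] $g\mapsto Vu_g$ and $g\mapsto V^tu_g$ have Hilbert--Schmidt norm $\lesssim1$;
\item[(b)] $g\mapsto(1-\Pi)Vu_g$, $g\mapsto\Lambda^{-1}\Pi Pu_g$ and $g\mapsto\Lambda^{-1}\Pi P^tu_g$ have Hilbert--Schmidt norm $\lesssim\sigma$.
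\end{itemize}
\end{lemma}

\begin{proof}
The map $g\mapsto\int g(t)h_t\,dt$ has squared Hilbert--Schmidt norm $\int\|h_t\|^2dt$. The coefficient of $Ve^{\zeta_t\cdot x}$ at $\xi\in\Gamma$ is a constant multiple of $\widehat V(\xi-\rho\omega_t)$, and similarly for $P$. So (a) and (b) follow from \eqref{m}.

For the average, note that
\[
|p(\rho\omega_t+\eta)|\gtrsim\tau|\eta|\big(|s_1|+|s_2-c|\big),\qquad s_1=\frac{\theta\cdot\eta}{|\eta|},\quad s_2=\frac{\omega_t\cdot\eta}{|\eta|},\quad c=-\frac{|\eta|}{2\rho}.
\]
Here $s_1,s_2$ are distributed as two coordinates of a uniform point of the unit sphere. That is, $s_2=(1-s_1^2)^{1/2}\cos\phi$, with $s_1$ and $\phi$ independent and uniform. The integral $\int_0^{2\pi}|\cos\phi-c'|^{-1/4}d\phi$ is bounded uniformly in $c'\in\R$, by the substitution $v=\cos\phi$ and Hölder's inequality with exponents $3$ and $3/2$. Hence
\[
\EE\frac1{|s_1|+|s_2-c|}\le\EE\,|s_1|^{-3/4}|s_2-c|^{-1/4}\lesssim\int_{-1}^1|s|^{-3/4}(1-s^2)^{-1/8}ds\lesssim1 .
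\]
Since also $w\ge\tau$, we get $\EE\,w(\rho\omega_t+\eta)^{-1}\lesssim(\tau\langle\eta\rangle)^{-1}$. Therefore $\EE\sigma^2\lesssim\int_{|\eta|>\tau}m+\varepsilon(\tau)\to0$.
\end{proof}

\begin{prop}\label{cgo}
Let $\delta>0$ be small and $\tau$ large. For $z\in\HH^2$ with $|z|\le2$, put
\[
Z^{in}_g=\int_0^1g(t)e^{\zeta_t\cdot x}z\,dt,\qquad g\in L^2(0,1).
\]
There is a closed subspace $\mathcal L\subset L^2(0,1)$ of codimension $o(\tau)$ on which \eqref{system} has a solution depending linearly on $g$, such that the maps
\[
g\mapsto\Lambda Z^\ell,\qquad g\mapsto U,\qquad g\mapsto\tau^{-1/2}X^{sc}
\]
have Hilbert--Schmidt norm $\lesssim\sigma+\delta$ on $\mathcal L$. If $M=M_1$ and $z=(1,k\theta/\tau)$, we can also arrange that $X$ is a Maxwell solution in $\mathcal C$ for all $g\in\mathcal L$.
\end{prop}

\begin{proof}
By Corollary \ref{kernel}, the system is solvable under $o(\tau)$ conditions on $g$, and the solution can be chosen linear and continuous in $g$. Impose also the conditions of Proposition \ref{apriori}. Square its estimate and sum over an orthonormal basis of the resulting subspace. Since $|(L_{\zeta_t}-M_0)z|\lesssim\tau$, Lemma \ref{average} gives the Hilbert--Schmidt bounds.

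Now let $M=M_1$, so that $M_0=-kS$, and let $z=(1,k\theta/\tau)$. The amplitude of $X^{in}$ is
\[
(L_{\zeta_t}+kS)z=\Big(\zeta_t+\frac{k^2}\tau\theta,\ \frac k\tau\,\zeta_t\times\theta\Big),
\]
which has no scalar parts. Thus in $\mathcal C$ the pair $\Psi$ of scalar parts of $X^{sc}$ is also that of $X$. Apply Lemma \ref{scalar} to $X$ in $\mathcal C$, and to $X^{sc}$ away from the translates of $\overline{B_1}$. We find that $\Psi\in\mathcal D_M$ and $\Xi=(D+M)\Psi\in\mathcal D_{-M}$ solve the homogeneous system \eqref{system} for the matrix $-M$. By Corollary \ref{kernel}, the map $g\mapsto\Psi$ has rank $o(\tau)$. We restrict to its kernel.
\end{proof}

Everything above remains true when $\theta$, $\omega_t$ and $\zeta_t$ are replaced by their negatives. The quantity $\sigma$ does not change, because $m$ is even. The corresponding space $\mathcal H'$ is dual to $\mathcal H$ under $\langle\cdot,\cdot\rangle$, and its operators $\Lambda$ and $\Pi$ are the transposes of those of $\mathcal H$.

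\subsection{Proof of Theorems \ref{thm2} and \ref{thm3}}
By Corollary \ref{cauchy} it is enough to prove Theorem \ref{thm3}. Let $z=(1,k\theta/\tau)$, and let $z'$ be either $(\theta,0)$ or $(0,\theta)$. Put
\[
x_t=(L_{\zeta_t}+kS)z,\qquad y_s=(-L_{\zeta_s}+kS)z' .
\]
Let $\K$ be the bilinear form on $L^2(0,1)$ with kernel
\begin{equation}\label{K}
\K(t,s)=\tau^{-1}\Big(\widehat{Q[M_1]}(\eta)z\cdot y_s-\widehat{Q[M_2^t]}(\eta)z'\cdot x_t\Big),\qquad\eta=\rho(\omega_s-\omega_t).
\end{equation}
We denote its trace norm by $\|\K\|_1$. The splitting in the next proof, and the test near the diagonal after it, follow \cite{C1}.

\begin{lemma}\label{trace}
We have $\EE\|\K\|_1\to0$ as $\tau\to\infty$.
\end{lemma}

\begin{proof}
Fix a small $\delta>0$. Proposition \ref{cgo}, applied to $M_1$, $\zeta_t$ and $z$, gives Maxwell solutions $X=X^{in}+X^{sc}$ for $g\in\mathcal L$. Applied to $M_2^t$, $-\zeta_s$ and $z'$, it gives solutions $Y=Y^{in}+Y^{sc}$ of $(D+M_2^t)Y=0$ for $g'$ in a subspace $\mathcal L'$. We write $Z'^{\,in}$ for the function $Z^{in}$ of the second family. Then
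\[
\tau\K(g,g')=\langle Q[M_1]Z^{in},Y^{in}\rangle-\langle Q[M_2^t]Z'^{\,in},X^{in}\rangle .
\]
Both $X^{in}$ and $Y^{in}$ are annihilated by the symmetric operator $D+M_0$, so $W(X^{in},Y^{in})=0$. Proposition \ref{ortho} therefore gives
\begin{equation}\label{zero}
W(X^{sc},Y^{in})-W(Y^{sc},X^{in})+W(X^{sc},Y^{sc})=0 .
\end{equation}

Test the equation $(D+M_0)X^{sc}=-VX$ against $\chi Y^{in}$, where $V=M_1-M_0$. This gives $W(X^{sc},Y^{in})=\langle VX,Y^{in}\rangle$. Insert \eqref{X}, and use \eqref{P} together with $(D+M_0)Y^{in}=0$. The result is
\[
W(X^{sc},Y^{in})=\langle Q[M_1]Z^{in},Y^{in}\rangle+\langle\Lambda Z^\ell,\Lambda^{-1}\Pi P^tY^{in}\rangle+\langle U,V^tY^{in}\rangle .
\]
The same formula holds for $W(Y^{sc},X^{in})$, with the two families exchanged.

By \eqref{zero}, the restriction of $\K$ to $\mathcal L\times\mathcal L'$ is thus a sum of five terms of the form $\langle Ag,A'g'\rangle$. Each has trace norm at most $\|A\|_{\HS}\|A'\|_{\HS}$. In four of them we attach the factor $\tau^{-1}$ to $X^{in}$ or $Y^{in}$. In $\tau^{-1}W(X^{sc},Y^{sc})$ we share it equally between the two arguments. Lemma \ref{average} and Proposition \ref{cgo} then give
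\begin{equation}\label{good}
\big\|\K|_{\mathcal L\times\mathcal L'}\big\|_1\lesssim(\sigma+\delta)(1+\sigma).
\end{equation}

It remains to account for the discarded directions, whose number is $n(\tau)=o(\tau)$. In each of the two potentials $Q=P-V^2$, write $V^2$ as a bounded function supported in $B_1$ plus a function of $L^1$ norm at most $\delta$. This splits $\K$ as $\K'+\K''$, where $\K''$ comes from the small $L^1$ parts. The form $\K''$ is an integral over $x$ of forms of rank one, and so $\|\K''\|_1\lesssim\delta$.

The other part satisfies $|\K'(t,s)|^2\le\langle\eta\rangle^2m_\delta(\eta)$, where $m_\delta$ is bounded, integrable, and independent of $\tau$ and $T$. For fixed $t,s$, the vector $\eta$ is uniformly distributed on the sphere of radius $r=2\rho\sin(|s-t|/2)$, and $dr/d|s-t|\gtrsim\tau$. Consequently,
\begin{equation}\label{hs}
\EE\|\K'\|_{\HS}^2\lesssim\tau^{-1}\int_{\R^3}\frac{\langle\eta\rangle^2}{|\eta|^2}\,m_\delta(\eta)\,d\eta\le C_\delta\tau^{-1}.
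\end{equation}

Let $\Theta,\Theta'$ be the orthogonal projections onto $\mathcal L,\mathcal L'$. Then
\[
\K(g,g')=\K(\Theta g,\Theta'g')+\K((1-\Theta)g,g')+\K(\Theta g,(1-\Theta')g').
\]
A form of rank $n$ has trace norm at most $n^{1/2}$ times its Hilbert--Schmidt norm. With \eqref{good}, this gives
\[
\|\K\|_1\lesssim(\sigma+\delta)(1+\sigma)+n(\tau)^{1/2}\|\K'\|_{\HS}
\]
for every $T$. The subspaces no longer appear, so they need not be chosen measurably in $T$. By Lemma \ref{average} and \eqref{hs}, $\limsup\EE\|\K\|_1\lesssim\delta$. Since $\K$ does not depend on $\delta$, the lemma follows.
\end{proof}

We now examine the kernel near the diagonal. For $r_0>0$ and large $\tau$,
\begin{equation}\label{diag}
\int_0^{r_0}\!\int_0^{1/2}|\K(t,t+r/\rho)|\,dt\,dr\le r_0\|\K\|_1 .
\end{equation}
For kernels of rank one this is the Cauchy--Schwarz inequality, and the general case follows from the singular value decomposition.

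Fix $T$, $t$ and $r$. Put $s=t+r/\rho$ and $n=\theta\times\omega_t$. As $\tau\to\infty$ we have $\eta\to rn$ and $z\to(1,0)$. Since $-(\theta+i\omega_t)\theta=1+in$, we also have
\[
\tau^{-1}y_s\to(1+in,0)\ \text{ if }z'=(\theta,0),\qquad\tau^{-1}y_s\to(0,1+in)\ \text{ if }z'=(0,\theta).
\]

We claim that, in the limit, the second term of \eqref{K} may be replaced by the analogue of the first. Let $V=M_2-M_0$. By the first expression in \eqref{P},
\begin{align*}
\widehat{Q[M_2]}(\eta)z\cdot y_s&=\widehat V(\eta)x_t\cdot y_s-\widehat{V^2}(\eta)z\cdot y_s,\\
\widehat{Q[M_2^t]}(\eta)z'\cdot x_t&=\widehat V(\eta)x_t\cdot y_s-\widehat{V^2}(\eta)x_t\cdot z' .
\end{align*}
The matrix $L_{\zeta_t}$ is antisymmetric and commutes with $\widehat{V^2}(\eta)$, and $|\zeta_t-\zeta_s|\le r$. Hence the two lines differ by $O(1+r)$, which disappears after division by $\tau$. This proves the claim.

By \eqref{column}, we conclude that
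\[
\K(t,t+r/\rho)\longrightarrow
\begin{cases}
\widehat{(q_1-q_2)}(rn),&z'=(\theta,0),\\[2pt]
-2r\,\widehat{(\kappa_1-\kappa_2)}(rn),&z'=(0,\theta).
\end{cases}
\]
Average \eqref{diag} over $T$, and apply Lemma \ref{trace} and Fatou's lemma. The vector $n$ is uniformly distributed on the unit sphere and $r_0$ is arbitrary, so both Fourier transforms vanish. Thus $\kappa_1=\kappa_2$ and $q_1=q_2$.

It follows that the compactly supported function $u=a_1-a_2$ solves
\[
\Delta u+\nabla(a_1+a_2)\cdot\nabla u=0 .
\]
By mollification, this equation can be tested against compactly supported functions in $H^1\cap L^\infty$. Choosing $e^{a_1+a_2}\overline u$ gives
\[
\int e^{a_1+a_2}|\nabla u|^2=0 .
\]
Since $\Re e^{a_1+a_2}>0$, we get $u=0$, that is, $\gamma_1=\gamma_2$. Finally, $\kappa_j^2=k^2\gamma_j\mu_j$ gives $\mu_1=\mu_2$. This proves Theorems \ref{thm2} and \ref{thm3}.\qed

\appendix

\section{Determination at the boundary}\label{app}

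We use harmonic functions with a pole near the boundary, as Alessandrini \cite{Al} did for the conductivity equation; see \cite{C2} for rough conductivities and \cite{CZ} for Maxwell's equations with $C^1$ parameters. We rely on two facts about a bounded Lipschitz domain.
\begin{itemize}
\item[(i)] The space $\mathcal X=\{E\in H_0(\curl,\Omega):\dv E=0\}$ embeds compactly in $L^2(\Omega)^3$ \cite{We,Pc}.
\item[(ii)] If $f\in W^{1,1}(\Omega)$, then $r^{-3}\int_{\Omega\cap B(x_0,r)}|f-f(x_0)|\to0$ as $r\to0$ for almost every $x_0\in\partial\Omega$, where $f(x_0)$ denotes the trace \cite[Section 5.3]{EG}.
\end{itemize}

\begin{prop}\label{boundary}
Under the hypotheses of Theorem \ref{thm3}, $\gamma_1=\gamma_2$ and $\mu_1=\mu_2$ almost everywhere on $\partial\Omega$.
\end{prop}

\begin{proof}
On $H(\curl,\Omega)$ consider the symmetric forms
\[
\mathfrak b_j(E,E')=\int_\Omega\mu_j^{-1}\curl E\cdot\curl E'-k^2\gamma_jE\cdot E' .
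\]
They induce operators $\mathcal T_j:H(\curl,\Omega)\to H_0(\curl,\Omega)^*$, whose kernels consist of the electric fields of the solutions of \eqref{M}. For such a field,
\[
\mathfrak b_j(E,E')=ik\int_\Omega H\cdot\curl E'-\curl H\cdot E',
\]
which depends on the solution only through $\nu\times H$. Let $E_j\in\ker\mathcal T_j$, and let $\widetilde E\in\ker\mathcal T_2$ have the Cauchy data of $E_1$. Then
\begin{equation}\label{ales}
\mathfrak b_1(E_1,E_2)=\mathfrak b_2(\widetilde E,E_2)=\mathfrak b_2(E_1,E_2).
\end{equation}

Next, $\mathcal T_j$ has closed range. Indeed, $H_0(\curl,\Omega)=\nabla H_0^1(\Omega)\oplus\mathcal X$. By (i), up to a compact form, $\mathfrak b_j$ is the direct sum of $-k^2\int\gamma_j\nabla u\cdot\nabla u'$ and $\int\mu_j^{-1}\curl E\cdot\curl E'+E\cdot E'$. Both are invertible by the Lax--Milgram theorem. So the range of $\mathcal T_j$ contains a closed subspace of finite codimension, and is itself closed.

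Let $x_0\in\partial\Omega$ satisfy (ii) for $\gamma_1$ and $\gamma_2$. Take $y_r$ on the axis of an exterior cone at $x_0$, with $|y_r-x_0|=r$. Let $\phi_r=c_r|x-y_r|^{-1}$, with $c_r>0$ chosen so that $\|\nabla\phi_r\|_{L^2(\Omega)}=1$. The interior and exterior cone conditions give
\[
|\nabla\phi_r(x)|^2\lesssim r\,(r+|x-x_0|)^{-4},\qquad x\in\Omega .
\]
Hence $\nabla\phi_r\to0$ weakly in $L^2$. By (ii) and the boundedness of $\gamma_j$, we also have $(\gamma_j-\gamma_j(x_0))\nabla\phi_r\to0$ strongly in $L^2$.

Since $\phi_r$ is harmonic, $\nabla\phi_r$ annihilates $\nabla H^1_0(\Omega)$. By (i), it tends to zero in the norm of $\mathcal X^*$. Therefore $\|\mathcal T_j\nabla\phi_r\|\to0$. As the range is closed, there are $E_{j,r}\in\ker\mathcal T_j$ with $E_{j,r}-\nabla\phi_r\to0$ in $H(\curl,\Omega)$. Inserting them in \eqref{ales} gives
\[
\gamma_1(x_0)-\gamma_2(x_0)=\lim_{r\to0}\int_\Omega(\gamma_1-\gamma_2)|\nabla\phi_r|^2=0 .
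\]
The symmetry $(E,H,\gamma,\mu)\mapsto(H,-E,\mu,\gamma)$ of \eqref{M} gives the same conclusion for $\mu$.
\end{proof}

\end{document}
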